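\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\p}{\partial}

\begin{document}

\title{Harmonic Measure Determines the Metric\\ near Rank One Locally Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the exit law of Brownian motion on the universal cover of a closed negatively curved manifold determines the metric. In every dimension $n\geqslant3$ we prove that it does so throughout a neighbourhood of any negatively curved locally symmetric metric. Two metrics in this neighbourhood either have mutually singular harmonic measures, or differ by a constant factor and a diffeomorphism isotopic to the identity. Neither of them is assumed to be symmetric. The question is treated as an anisotropic Calder\'on problem in which the boundary lies at infinity and the coefficients do not decay.

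\medskip
\noindent{\bf Keywords}: harmonic measure; negative curvature; rigidity; Calder\'on problem; unique continuation

\medskip
\noindent{\bf Mathematics Subject Classification (2020)}: 53C24, 35R30, 31C35, 58J65, 35B60
\end{abstract}

\section{Introduction and main results}

Subsection~\ref{background} describes the problem and collects the potential theory that we need, and Subsection~\ref{results} states the theorems. Section~\ref{ucp} proves an estimate for harmonic functions near infinity. In Section~\ref{kernels} it is used to build a kernel linking two metrics, and in Section~\ref{rigidity} the kernel is shown to force the metrics to agree.

\subsection{Background: measures at infinity}\label{background}

\paragraph{Harmonic measure.} Let $M$ be a closed connected manifold of dimension $n$, with universal cover $X$, deck group $\Gamma$ and a base point $o\in X$. All metrics are smooth, and a metric on $M$ is identified with its lift. A negatively curved metric $g$ on $M$ gives a compactification $\overline X=X\cup\p X$, which by the Morse lemma is the same for all such metrics. Brownian motion started at $x$ converges almost surely to a point of $\p X$ \cite{Sullivan}. The law $\nu_x$ of the limit is the harmonic measure, and we write $\nu=\nu_o$.

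Let $G$ be the Green function of $-\Delta_g$ on $X$ which vanishes at infinity. We use three classical facts. For the first two see \cite{Ancona, AS}, and for the third \cite{Kaimanovich, Ledrappier88}.
\begin{itemize}
\item[(M1)] The Martin kernel $K(x,\xi)=\lim_{y\to\xi}G(x,y)/G(o,y)$ is positive and continuous on $X\times\p X$ and harmonic in $x$, and $\dd\nu_x=K(x,\cdot)\,\dd\nu$. Every nonnegative harmonic function is the integral of $K$ against a unique measure. The measure $\nu$ has full support and no atoms.
\item[(M2)] The Na\"im kernel $\Theta(x,y)=G(x,y)/(G(o,x)\,G(o,y))$ extends to a positive continuous function on the pairs of distinct points of $\overline X\setminus\{o\}$.
\item[(M3)] The measure $\Theta(\xi,\eta)\,\dd\nu(\xi)\,\dd\nu(\eta)$ on the pairs of distinct points of $\p X$ is $\Gamma$-invariant and ergodic.
\end{itemize}

\paragraph{Rigidity questions.} A metric defines three natural measure classes on $\p X$: the Patterson--Sullivan class, the visual class and the harmonic class \cite{Ledrappier95}. Well-known conjectures of Katok, Ledrappier and Sullivan compare two different classes of a single metric \cite{Katok, Ledrappier90, Sullivan}. Our subject is the other kind of comparison, between the same class of two different metrics.

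For the Patterson--Sullivan class this is the marked length spectrum problem of Burns and Katok \cite{BK}. It was solved for surfaces by Otal \cite{Otal} and Croke \cite{Croke}, and locally in all dimensions by Guillarmou and Lefeuvre \cite{GL}. For the visual class, lengths are replaced by unstable Jacobians, and the resulting problem has been studied near hyperbolic metrics in \cite{BEHLW}.

For the harmonic class the case of surfaces is classical. The class depends only on the conformal structure. It also determines this structure, because the boundary map between two distinct points of Teichm\"uller space is singular \cite{Kuusalo}. Conformal invariance is lost when $n\geqslant3$, and we know of no earlier uniqueness theorem in these dimensions, local or global.

\paragraph{The Calder\'on problem.} On a compact manifold with boundary, the Na\"im kernel is, up to normalization, the kernel of the Dirichlet-to-Neumann map off the diagonal. That this map determines a smooth metric in dimensions $n\geqslant3$ was proved very recently in \cite{OpenAI}; see also \cite{CFKU, CJLT}. These proofs continue a function of two points which solves one equation in each variable. They start from an open set where the coefficients agree, obtained from their boundary jets, and then enlarge this set.

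In our problem there is no such set to start from. The difference of the metrics is periodic, so it is as large near infinity as anywhere else, and it has no boundary jets.

\subsection{Rigidity near locally symmetric metrics}\label{results}

\paragraph{The main theorem.} Objects belonging to a metric $g_j$ carry the index $j$. From now on $n\geqslant3$ and $N=10n+24$.

\begin{theorem}\label{main}
Let $(M,g_0)$ be a closed locally symmetric manifold of negative sectional curvature and dimension $n\geqslant3$. There is $\varepsilon>0$ with the following property. If $g_1$ and $g_2$ are metrics on $M$ with $\norm{g_j-g_0}_{C^N}<\varepsilon$, and their harmonic measures $\nu_1$ and $\nu_2$ are not mutually singular, then
\[g_2=c\,F^\ast g_1\]
for a constant $c>0$ and a smooth diffeomorphism $F$ isotopic to the identity.
\end{theorem}

Scaling and isotopy preserve the harmonic class, so the conclusion cannot be improved. Real, complex, quaternionic and octonionic hyperbolic manifolds are all covered.

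\begin{corollary}\label{green}
The same conclusion holds for two metrics in this neighbourhood if $G_1(x,y)/G_2(x,y)$ is bounded above and below by positive constants on the pairs of points at distance at least one.
\end{corollary}

\paragraph{Mixed kernels.} The proof has two halves. Let $d$ be the distance function of $g_2$ on $X$, and let $\Omega_r=\{(x,y)\in X\times X:d(x,y)>r\}$. A real function $H(x,y)$ is called \emph{jointly harmonic} if it is $g_1$-harmonic in $x$ and $g_2$-harmonic in $y$. Such a function is harmonic for the product metric, so it is smooth and has the unique continuation property.

\begin{definition}
A mixed kernel for the pair $(g_1,g_2)$ is a jointly harmonic function $H\not\equiv0$ on some $\Omega_r$ such that $H(\gamma x,\gamma y)=H(x,y)$ for all $\gamma\in\Gamma$, and $H(x,y)\to0$ as $d(x,y)\to\infty$.
\end{definition}

When $g_1=g_2$, the Green function is an example.

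\begin{theorem}\label{existence}
Let $g_0$ be as in Theorem~\ref{main}. If $g_1$ and $g_2$ are sufficiently $C^4$-close to $g_0$, and $\nu_1$ and $\nu_2$ are not mutually singular, then $(g_1,g_2)$ has a mixed kernel.
\end{theorem}

The second half does not need symmetry.

\begin{theorem}\label{kernelRigidity}
Let $g_0$ be any negatively curved metric on $M$. If $g_1$ and $g_2$ are sufficiently $C^N$-close to $g_0$ and have a mixed kernel, then $g_2=c\,F^\ast g_1$ with $c$ and $F$ as in Theorem~\ref{main}.
\end{theorem}

The main new tool is Proposition~\ref{holder}, a H\"older stability estimate from the boundary at infinity for perturbations with no decay. In the proof of Theorem~\ref{kernelRigidity} we adapt the continuation and the transfer of harmonic functions from \cite{OpenAI}, and the integrations by parts from \cite{CFKU}. Compactness of $M$ then replaces the missing set of agreement. Our results are local: we do not decide whether the harmonic class determines an arbitrary negatively curved metric.

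\section{Unique continuation from infinity}\label{ucp}

In this section $(X,g_0)$ is a symmetric space whose maximal sectional curvature is $-1$. A metric $g$ on $X$ is called \emph{$\varepsilon$-close} if $\norm{g-g_0}_{C^4(X,g_0)}\leqslant\varepsilon$. It need not be periodic, so the condition is preserved by all isometries of $g_0$. The number $\varepsilon$ is always so small that the curvature of $g$ lies in $[-5,-1/2]$.

\subsection{Boxes and traces}

Choose a point $\infty\in\p X$. In horospherical coordinates $X=\mathcal N\times\R$ and $\p X=\mathcal N\cup\{\infty\}$, where $\mathcal N$ is a nilpotent group with stratified Lie algebra $\mathfrak v\oplus\mathfrak z$, and $(\xi,t)\to\xi$ as $t\to+\infty$. We have
\[
g_0=\dd t^2+e^{2t}g_{\mathfrak v}+e^{4t}g_{\mathfrak z},\qquad
\Delta_{g_0}=\p_t^2+h\,\p_t+e^{-2t}\Delta_{\mathfrak v}+e^{-4t}\Delta_{\mathfrak z}.
\]
Here $g_{\mathfrak v},g_{\mathfrak z},\Delta_{\mathfrak v},\Delta_{\mathfrak z}$ are left-invariant and $h=\dim\mathfrak v+2\dim\mathfrak z$. In the real hyperbolic case $\mathcal N=\R^{n-1}$ and $\mathfrak z=0$. Left translations, and dilations combined with shifts of $t$, form a transitive group of isometries preserving $\dd t$. Hence all covariant derivatives of $\dd t$ are bounded. Moreover $\Hess_{g_0}t\geqslant g_0-\dd t^2$.

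Let $B(\xi,\varrho)$ denote the balls of the left-invariant Carnot--Carath\'eodory distance on $\mathcal N$. The \emph{box} $Q_s(\xi)$ and its \emph{base} $B_s(\xi)\subset\p X$ are
\[B_s(\xi)=B(\xi,e^{-s}),\qquad Q_s(\xi)=B_s(\xi)\times\left]s,\infty\right[.\]
We omit $\xi$ when it is the identity element. The isometries above map any box onto $Q_0$. The base carries Haar measure, and $\abs{B_s(\xi)}=e^{-hs}\abs{B_0}$.

The Harnack inequality at infinity \cite[Section 5]{AS}, \cite{Ancona} has the following form. There are $\ell\geqslant1$ and $C$, independent of the $\varepsilon$-close metric $g$, such that
\begin{equation}\label{bhp}
\sup_{Q_s(\xi)}\frac uv\leqslant C\inf_{Q_s(\xi)}\frac uv
\end{equation}
whenever $u$ and $v$ are positive and $g$-harmonic in $Q_{s-\ell}(\xi)$ and tend to zero on its base. The inequality is usually stated for cones, with constants depending only on the dimension and the curvature bounds. To pass to boxes, take the $g$-geodesic from $\infty$ to $\xi$ as the axis and put the vertex at height $s-\ell/2$. By the Morse lemma, for a uniformly large $\ell$, the cone of aperture $\pi/4$ lies in $Q_{s-\ell+1}(\xi)$ and the truncated cone of aperture $\pi/8$ contains $Q_s(\xi)$.

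A function $v$ as in \eqref{bhp} will be called a \emph{reference function} for $Q_s(\xi)$. Let $u$ be $g$-harmonic in $Q_s(\xi)$, and let $w=u/v$ be bounded. Applying \eqref{bhp} to $(\sup w)v-u$ and $u-(\inf w)v$ in successively smaller boxes gives
\begin{equation}\label{osc}
\osc_{Q_{s'}(\xi)}w\leqslant C\,e^{-\alpha(s'-s)}\sup_{Q_s(\xi)}\abs w,\qquad s'\geqslant s,
\end{equation}
with a uniform $\alpha\in\left]0,1\right]$. The same applies around every point of the base. Thus $w$ extends continuously to $B_s(\xi)$, and we call these boundary values its \emph{trace}.

\subsection{A Carleman estimate}

Fix $\psi\in C^\infty(\mathcal N)$ with $0\leqslant\psi\leqslant1$, equal to $0$ in $B(1/4)$ and to $1$ outside $B(1/2)$.

\begin{lemma}\label{carleman}
There are $\varepsilon>0$, $t_0\geqslant4$ and $A_0\geqslant1$ such that for $\varepsilon$-close $g$, for $A\geqslant A_0$ and for $\tau\geqslant0$, the weight $\Phi=At-\tau(e^{-t/2}+\psi)$ satisfies
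\[\norm{e^\Phi f}_{L^2}\leqslant\norm{e^\Phi\Delta_gf}_{L^2},\qquad f\in C^\infty_{\mathrm c}(\{t>t_0\}).\]
\end{lemma}

\begin{proof}
All operations refer to $g$. We write $o(1)$ for quantities which are uniformly small when $\varepsilon$ is small and $t_0$ and $A_0$ are large. Put $\mu=A+\frac\tau2e^{-t/2}$. The covariant derivatives of $\psi$ of orders one to four are $O(e^{-t})$, and $\tau e^{-t}=o(1)\mu$. Therefore
\[
\dd\Phi=\mu\,(\dd t+o(1)),\qquad\Hess\Phi\geqslant\mu\left(g-\tfrac32\dd t^2-o(1)g\right),
\]
and $\abs{\Delta\Phi}+\abs{\Delta^2\Phi}+\abs{\Delta\mu}\leqslant C\mu$.

With $z=e^\Phi f$ we have $e^\Phi\Delta f=Sz-Bz$, where $S=\Delta+\abs{\nabla\Phi}^2$ and $B=2\nabla\Phi\cdot\nabla+\Delta\Phi$. Integration by parts gives
\begin{multline*}
\norm{Sz-Bz}^2=\norm{Sz}^2+\norm{Bz}^2\\
+\int\Bigl(4\Hess\Phi(\nabla z,\nabla z)+\bigl(4\Hess\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\bigr)z^2\Bigr).
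\end{multline*}
The coefficient of $z^2$ is at least $-(2+o(1))\mu^3$. Since
\[\mu\,\dd t(\nabla z)=\tfrac12Bz+O(\mu\abs z)+o(1)\mu\abs{\nabla z},\]
we also have $4\Hess\Phi(\nabla z,\nabla z)\geqslant3\mu\abs{\nabla z}^2-(Bz)^2-C\mu z^2$. Finally,
\[
\int\mu\abs{\nabla z}^2=\int\left(\mu\abs{\nabla\Phi}^2+\tfrac12\Delta\mu\right)z^2-\int\mu z\,Sz\geqslant(1-o(1))\int\mu^3z^2-\tfrac13\norm{Sz}^2.
\]
Together these give $\norm{Sz-Bz}^2\geqslant(1-o(1))\int\mu^3z^2\geqslant\norm z^2$.
\end{proof}

\begin{corollary}\label{cutoff}
There are $b>0$ and $t_1\geqslant3$ with the following property. Let $g$ and $A$ be as in Lemma~\ref{carleman}, let $E\geqslant A+h$ and let $\theta\geqslant0$. Suppose that $u$ is $g$-harmonic in $B(3/4)\times\left]2,\infty\right[$ and that $\abs u\leqslant e^{-Et}+\theta e^{ht/2}$ there. Then
\[
\abs{u(\xi,t)}\leqslant C_{A,E}\,e^{-At}\,e^{\tau b/10}\left(e^{-\tau b}+e^{(A+h)T}\bigl(e^{-ET}+\theta\bigr)\right)
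\]
whenever $\tau\geqslant0$, $\xi\in B(1/8)$ and $t_1\leqslant t\leqslant T-1$.
\end{corollary}

\begin{proof}
Apply the lemma to $\chi_1(\xi)\chi_2(t)u$. Here $\chi_1$ is supported in $B(2/3)$ and equals one in $B(1/2)$, while $\chi_2$ is supported in $\left]t_0,T+1\right[$ and equals one in $[t_0+1,T]$. A unit ball at height $t$ projects onto a set of diameter $O(e^{-t})$ in $\mathcal N$. So, after increasing $t_0$, interior estimates bound $\nabla u$ on the support by a constant times the bound for $u$.

The derivatives of the cutoff are supported where $t\geqslant T$, or where $e^{-t/2}+\psi\geqslant b$ with $b=e^{-(t_0+1)/2}$. The volume element is comparable to $e^{ht}\,\dd\xi\,\dd t$. Hence
\[\norm{e^\Phi\chi_1\chi_2u}_{L^2}\leqslant C\left(e^{-\tau b}+e^{(A+h)T}\bigl(e^{-ET}+\theta\bigr)\right).\]
Choose $t_1\geqslant t_0+2$ so large that the unit ball around each $(\xi,t)$ in the statement lies in $B(1/4)\times\{e^{-t/2}\leqslant b/10\}$. The interior estimate in this ball gives the claim.
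\end{proof}

\subsection{From the symmetric metric to its perturbations}

For $g_0$ itself, a harmonic function cannot decay faster than the Green function. Results of this kind are known \cite{BS, Mazzeo}, and the version we need follows quickly from the above.

\begin{lemma}\label{free}
Let $u$ be $g_0$-harmonic in $Q_0$, and let $u=O(e^{-\beta t})$ in $B(9/10)\times\left]1,\infty\right[$ for some $\beta>h$. Then $u\equiv0$.
\end{lemma}

\begin{proof}
For $\chi\in C^\infty_{\mathrm c}(B(1/20))$ and $\xi\in B(4/5)$ put
\[u_\chi(\xi,t)=\int\chi(\zeta)\,u(\zeta\xi,t)\,\dd\zeta=\int\chi(\zeta\xi^{-1})\,u(\zeta,t)\,\dd\zeta.\]
This function is $g_0$-harmonic, and $Du_\chi=O(e^{-\beta t})$ for every left-invariant differential operator $D$ on $\mathcal N$. The equation then gives $(\p_t^2+h\p_t)Du_\chi=O(e^{-(\beta+2)t})$. No nonzero combination of $1$ and $e^{-ht}$ is $O(e^{-\beta t})$, so integration from $t=\infty$ gives $Du_\chi=O(e^{-(\beta+2)t})$. By induction $u_\chi=O(e^{-Et})$ for every $E$.

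Use Corollary~\ref{cutoff} with $\theta=0$ and $E>A+h$. Letting first $T\to\infty$ and then $\tau\to\infty$ shows that $u_\chi=0$ in $B(1/8)\times\left[t_1,\infty\right[$. As $\chi$ is arbitrary, $u$ vanishes there too, and so in all of $Q_0$ by analyticity.
\end{proof}

This expansion argument is not available for a perturbation without decay. Instead we use compactness on one scale and then iterate, in the manner of Avellaneda and Lin \cite{AL}.

\begin{lemma}\label{onestep}
For every $\sigma>0$ there are $\varepsilon>0$ and $C$ such that
\[
\sup_{Q_{s+1}(\xi)}\abs w\leqslant\sigma\sup_{Q_s(\xi)}\abs w+C\,e^{hs/2}\norm w_{L^2(B_s(\xi))}
\]
whenever $g$ is $\varepsilon$-close, $v$ is a reference function for $Q_s(\xi)$, $u$ is $g$-harmonic in $Q_s(\xi)$, and $w=u/v$ is bounded.
\end{lemma}

\begin{proof}
By an isometry we may take the box to be $Q_0$. If the claim fails, there are $(1/i)$-close metrics $g^i$ and quotients $w_i=u_i/v_i$ with
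\[\sup_{Q_0}\abs{w_i}=1,\qquad\sup_{Q_1}\abs{w_i}>\sigma,\qquad\norm{w_i}_{L^2(B_0)}\to0.\]
Normalize $v_i(p_0)=1$ at a fixed $p_0\in Q_0$.

Fix a point $p$ at height $-\ell-2$, and let $\varrho$ be the $g_0$-distance from $p$. Since $\Delta_{g_0}\varrho\geqslant h$, the function $e^{-(h-\alpha/2)\varrho}$ is $g^i$-superharmonic in $\{\varrho\geqslant1\}$ for large $i$. The Harnack inequality and the maximum principle therefore bound the Green function of $g^i$ by
\[G^i(p,\cdot)\leqslant C\,G^i(p,p_0)\,e^{-(h-\alpha/2)\varrho}\]
in this set. Comparing $v_i$ with $G^i(p,\cdot)$ by \eqref{bhp}, we get $v_i\leqslant Ce^{-(h-\alpha/2)t}$ in $Q_0$.

Along a subsequence, $u_i$ and $v_i$ converge locally uniformly in $Q_0$ to $g_0$-harmonic functions $u$ and $v>0$. By \eqref{osc} and interior estimates the $w_i$ are equicontinuous on compact subsets of $Q_0\cup B_0$. We may thus assume that they converge there, locally uniformly, to $w=u/v$. Then $\sup_{Q_1}\abs w\geqslant\sigma$, while $w=0$ on $B_0$.

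By \eqref{osc} again, $w=O(e^{-\alpha t})$ over $B(9/10)$. Hence $u=O(e^{-(h+\alpha/2)t})$ there, and Lemma~\ref{free} gives $u\equiv0$. This is a contradiction.
\end{proof}

Iteration of the lemma yields only a finite order of decay. That is enough, because the threshold $A_0$ in Lemma~\ref{carleman} does not grow as $\varepsilon$ decreases.

\begin{proposition}\label{holder}
There is $\varepsilon>0$ with the following property. Let $g$ be $\varepsilon$-close and let $v$ be a reference function for $Q_s(\xi)$. Then there is $C$ such that
\[
\sup_{Q_{s+t_1}(\xi)}\abs w\leqslant C\norm w_{L^2(B_s(\xi))}^{4/5}\Bigl(\sup_{Q_s(\xi)}\abs w\Bigr)^{1/5}
\]
for every bounded $w=u/v$ with $u$ being $g$-harmonic in $Q_s(\xi)$.
\end{proposition}

\begin{proof}
We may assume that the box is $Q_0$ and that $\sup\abs w=1$. The function $v$ is bounded in $Q_0$. By the Harnack inequality there is $A\geqslant A_0$, independent of $g$ and $v$, such that $v\geqslant c_ve^{-At}$ in $B(1/8)\times\left[t_1,\infty\right[$. Put $E=10(A+h)$, and choose $\varepsilon$ so that Lemma~\ref{carleman} holds and Lemma~\ref{onestep} holds with $\sigma=e^{-E}$.

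Let $\theta=e^{-ET}$ be any positive upper bound for $\norm w_{L^2(B_0)}$. It suffices to prove $\abs w\leqslant C\theta^{4/5}$ in $Q_{t_1}$, and this is trivial unless $T\geqslant t_1+3$. Iterating Lemma~\ref{onestep} from $Q_2(\xi)\subset Q_0$ gives
\begin{equation}\label{iterated}
\sup_{Q_j(\xi)}\abs w\leqslant C\bigl(e^{-Ej}+\theta e^{hj/2}\bigr),\qquad\xi\in B(3/4),\quad j=2,3,\dots
\end{equation}
Taking $j=\lfloor T\rfloor-1$ shows that $\abs w\leqslant C\theta^{9/10}$ for $t>T-1$.

By \eqref{iterated}, Corollary~\ref{cutoff} also applies to a fixed multiple of $u$. We have $e^{(A+h)T}=\theta^{-1/10}$, and we choose $\tau$ so that $e^{-\tau b}=\theta^{9/10}$. This gives $\abs u\leqslant Ce^{-At}\theta^{81/100}$ in $B(1/8)\times[t_1,T-1]$. Divide by $v$, and note that $B_{t_1}\subset B(1/8)$.
\end{proof}

\section{Mixed kernels}\label{kernels}

\subsection{From harmonic measure to a kernel at infinity}

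\begin{lemma}\label{naim}
If $\nu_1$ and $\nu_2$ are not mutually singular, then $\nu_1=c\,\nu_2$ for a positive continuous function $c$, and there is a constant $\kappa>0$ with
\[c(\xi)\,c(\eta)\,\Theta_1(\xi,\eta)=\kappa\,\Theta_2(\xi,\eta),\qquad\xi\neq\eta.\]
\end{lemma}

\begin{proof}
The two invariant ergodic measures in (M3) are not mutually singular, so they are proportional: $\nu_1\otimes\nu_1=\kappa\,(\Theta_2/\Theta_1)\,\nu_2\otimes\nu_2$. Integrate the second variable over a small open set. This shows that $\nu_1$ has a positive continuous density with respect to $\nu_2$ away from the closure of that set. The set is arbitrary, so the first claim follows. The identity then holds almost everywhere, and everywhere by continuity and full support.
\end{proof}

The next proof uses a singular value expansion, as in the interior extension lemma of \cite{CJLT}. What matters is that the exponent in Proposition~\ref{holder} exceeds $1/2$.

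\begin{proof}[Proof of Theorem~\ref{existence}]
Scale the metrics so that Section~\ref{ucp} applies. Put $v_j=G_j(o,\cdot)$ and
\[a(x,\eta)=\kappa^{-1}c(\eta)\,\Theta_1(x,\eta),\qquad b(\xi,y)=c(\xi)^{-1}\Theta_2(\xi,y).\]
By (M1), $v_1(x)a(x,\eta)$ is $g_1$-harmonic in $x$, and $v_2(y)b(\xi,y)$ is $g_2$-harmonic in $y$. By Lemma~\ref{naim}, $a$ and $b$ restrict to the same positive function $\Psi$ on the pairs of distinct boundary points.

A \emph{local solution} at such a pair $(\xi_0,\eta_0)$ will mean a continuous function $Z$ on a neighbourhood of it in $\overline X\times\overline X$, such that $Z=\Psi$ on $\p X\times\p X$ and $v_1(x)v_2(y)Z(x,y)$ is jointly harmonic in the interior.

\smallskip\noindent\emph{Existence.} Take $\infty\neq\xi_0,\eta_0$. Choose boxes centred at $\xi_0$ and $\eta_0$ with disjoint closures, so small that $v_1$ and $v_2$ are reference functions for them. Call their bases $B$ and $B'$, and let $\Lambda\colon L^2(B')\to L^2(B)$ be the integral operator with kernel $\Psi$.

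For $f\in L^2(B')$, the function $x\mapsto\langle a(x,\cdot),f\rangle$ is bounded by $C\norm f$ because of (M2), and its trace is $\Lambda f$. Proposition~\ref{holder} applies to it, and likewise on the other side. We obtain
\begin{align*}
\abs{\langle a(x,\cdot),f\rangle}&\leqslant C\norm{\Lambda f}^{4/5}\norm f^{1/5},\\
\abs{\langle b(\cdot,y),e\rangle}&\leqslant C\norm{\Lambda^\ast e}^{4/5}\norm e^{1/5},
\end{align*}
for $x$ and $y$ in smaller boxes, including their bases. Let $\Lambda f_i=\sigma_ie_i$, with $\sigma_i>0$, be a singular value decomposition, and set
\[
Z(x,y)=\sum_l\ \sum_{2^{-l-1}<\sigma_i\leqslant2^{-l}}\sigma_i^{-1}\,\langle a(x,\cdot),f_i\rangle\,\langle b(\cdot,y),e_i\rangle.
\]
The inner sums are finite, and empty for large negative $l$. The projection of $a(x,\cdot)$ onto the span of the $f_i$ in the $l$th sum has norm at most $C2^{-4l/5}$, and similarly for $b$. So the $l$th sum is $O(2^{-3l/5})$ and the series converges uniformly.

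Each term becomes jointly harmonic after multiplication by $v_1(x)v_2(y)$. On the product of the bases the series is $\sum\sigma_ie_i(\xi)f_i(\eta)=\Psi(\xi,\eta)$. Thus $Z$ is a local solution.

\smallskip\noindent\emph{Uniqueness.} Let $Z$ be the difference of two local solutions. For $\eta\in\p X$ near $\eta_0$, the function $v_1Z(\cdot,\eta)$ is a locally uniform limit of $g_1$-harmonic functions, and $Z(\cdot,\eta)$ has zero trace. By Proposition~\ref{holder} it vanishes in a box independent of $\eta$. For $x$ in this box $Z(x,\cdot)$ has zero trace, and the proposition applies again. So any two local solutions agree near $(\xi_0,\eta_0)$.

\smallskip\noindent\emph{Invariance.} The measure $\Psi\,\nu_1\otimes\nu_2=\Theta_2\,\nu_2\otimes\nu_2$ is $\Gamma$-invariant. By (M1) this means that
\[\Psi(\gamma\xi,\gamma\eta)\,K_1(\gamma^{-1}o,\xi)\,K_2(\gamma^{-1}o,\eta)=\Psi(\xi,\eta).\]
Also $v_j(\gamma x)/v_j(x)\to K_j(\gamma^{-1}o,\xi)$ as $x\to\xi$. Hence, if $H=v_1v_2Z$ comes from a local solution at $(\gamma\xi_0,\gamma\eta_0)$, then $H(\gamma x,\gamma y)$ comes from one at $(\xi_0,\eta_0)$.

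Let $U\subset X$ be bounded and open with $\Gamma U=X$. The pairs of endpoints of the $g_2$-geodesics meeting $\overline U$ form a compact set $\Sigma$. By uniqueness, finitely many local solutions glue, after shrinking their domains, to a function $Z$ near $\Sigma$. Pairs $(x,y)$ with midpoint in $U$ and $d(x,y)\to\infty$ accumulate only on $\Sigma$. So $H=v_1v_2Z$ is defined and positive on such pairs for large $d(x,y)$, and tends to zero.

Only finitely many $\gamma$ satisfy $U\cap\gamma^{-1}U\neq\emptyset$. For each of them $H(\gamma x,\gamma y)=H(x,y)$ near $\Sigma\cap\gamma^{-1}\Sigma$, and therefore for all sufficiently distant pairs with midpoint in $U\cap\gamma^{-1}U$. Thus $H$ extends by invariance to a mixed kernel on $\Omega_r$ for some large $r$.
\end{proof}

\subsection{Continuation towards the diagonal}

Until the end of the proof of Theorem~\ref{kernelRigidity}, $g_0$ is any negatively curved metric on $M$, and $g_1$ and $g_2$ lie in a small $C^{N-4}$-neighbourhood of it. We write
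\[g=g_2,\qquad\delta=\norm{g_1-g_2}_{C^2}.\]
Geometric operations without an index refer to $g$ or to $g\oplus g$. Apart from those in the proof of Lemma~\ref{extension}, constants are uniform over the neighbourhood and independent of $H$.

For $x\neq y$ we identify $T_xX$ with $T_yX$ by parallel transport along the joining geodesic, and $\perp$ denotes the component orthogonal to it.

\begin{lemma}\label{hessian}
There is $c>0$ such that every $V=(V_1,V_2)\in T_xX\oplus T_yX$ satisfies
\[\Hess d\,(V,V)\geqslant c\min(d,1)\bigl(\abs{V_1^\perp}^2+\abs{V_2^\perp}^2\bigr),\]
and, when $d\leqslant1$,
\[\Hess(d^2/2)(V,V)\geqslant c\bigl(\abs{V_1-V_2}^2+d^2\abs{V_2^\perp}^2\bigr).\]
\end{lemma}

\begin{proof}
Parametrize the geodesic by $[0,1]$, and let $J$ be the Jacobi field with end values $V_1$ and $V_2$. By the second variation formula and negative curvature, $\Hess(d^2/2)(V,V)\geqslant c\int_0^1(\abs{J'}^2+d^2\abs{J^\perp}^2)$. The same bound holds for $d\Hess d\,(V,V)$ with $(J^\perp)'$ in place of $J'$. Now use $\abs{V_1-V_2}^2\leqslant\int\abs{J'}^2$ and
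\[\sup\abs{J^\perp}^2\leqslant(d^{-2}+d^{-1})\int_0^1\bigl(\abs{(J^\perp)'}^2+d^2\abs{J^\perp}^2\bigr).\qedhere\]
\end{proof}

A function $\varphi$ is \emph{pseudoconvex} at a point, for a given metric, if $\nabla\varphi\neq0$ there and $\Hess\varphi(e,e)+\Hess\varphi(e',e')>0$ for $e=\nabla\varphi/\abs{\nabla\varphi}$ and all unit vectors $e'\perp e$. H\"ormander's Carleman estimate \cite[Theorem 8.3.1]{Hormander} then states that, for a small ball $U$ around the point and all large $\tau$,
\begin{equation}\label{hormander}
\norm{e^{\tau\varphi}f}_{L^2}\leqslant C\norm{e^{\tau\varphi}\Delta f}_{L^2},\qquad f\in H^2_0(U).
\end{equation}

The following is a form of the extension criterion of \cite[Proposition 3.3]{OpenAI}; see also \cite{CJLT} and \cite[Proposition 2.2]{CFKU}. We include a short proof, modelled on Ehrenpreis's proof of the Hartogs theorem \cite{Ehrenpreis}.

\begin{lemma}\label{extension}
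Let $\rho(x,y)$ and $\varphi(x,y)=\varphi_1(x)+\varphi_2(y)$ be smooth near $z_0=(x_0,y_0)$ and vanish at $z_0$. Assume that $\varphi_1$ is pseudoconvex at $x_0$ for $g_1$, that $\varphi_2$ is pseudoconvex at $y_0$ for $g_2$, and that $\varphi<\rho$ in a punctured neighbourhood of $z_0$. Then a jointly harmonic function $H$ on $\{\rho>0\}$ near $z_0$ extends jointly harmonically to a neighbourhood of $z_0$.
\end{lemma}

\begin{proof}
Let $P_1$ be $\Delta_{g_1}$ acting in $x$, and let $P_2$ be $\Delta_{g_2}$ acting in $y$. We work in a small product $U_1\times U_2$ with \eqref{hormander} valid in each factor. Take $\chi\in C^\infty_{\mathrm c}(U_1\times U_2)$ equal to one near $z_0$, and $\beta>0$ with $\varphi\leqslant\rho-3\beta$ on $\supp\dd\chi$.

Since $\dd\rho=\dd\varphi\neq0$ at $z_0$, there is a neighbourhood $O$ of $z_0$ on which $\chi=1$ and $\varphi>-\beta$, and for which $O\cap\{\rho>0\}$ is connected. Choose $\sigma\in\left]0,\beta\right[$ so that $O$ meets $\{\varphi>\sigma\}$. Let $H_0$ be a smooth function on $U_1\times U_2$ equal to $H$ where $\rho\geqslant\sigma$. Put
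\[f_j=\chi P_jH_0,\qquad e=P_2f_1-P_1f_2.\]
The $f_j$ are supported in $\{\rho\leqslant\sigma\}$. As $P_1$ and $P_2$ commute, $e$ is supported in $\supp\dd\chi\cap\{\rho\leqslant\sigma\}$, where $\varphi\leqslant-2\beta$.

Let $\Pi_\tau$ be the orthogonal projection of $L^2(U_1,e^{2\tau\varphi_1})$ onto the closed subspace $P_1H^2_0(U_1)$. Then $S_\tau=P_1^{-1}\Pi_\tau$ is a left inverse of $P_1$ on $H^2_0(U_1)$, and by \eqref{hormander} it is uniformly bounded in the weighted norm. Let it act in $x$, and set $w_\tau=S_\tau f_1$. Then
\[P_2w_\tau-f_2=S_\tau e,\qquad P_2(P_1w_\tau-f_1)=(\Pi_\tau-1)e.\]
All these functions are smooth and compactly supported in $y$, with values in $L^2(U_1)$. Using \eqref{hormander} in $y$, we find that
\[
\norm{e^{\tau\varphi}(P_jw_\tau-f_j)}+\norm{e^{\tau\varphi}(w_{\tau+1}-w_\tau)}\leqslant Ce^{-2\beta\tau},\qquad j=1,2.
\]
We also have $\norm{e^{\tau\varphi}w_\tau}\leqslant Ce^{\sigma\tau}$.

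Hence $w_\tau$ converges in $L^2(O)$ as $\tau\to\infty$ through the integers. The limit $w$ satisfies $P_jw=P_jH_0$ and vanishes where $\varphi>\sigma$. So $H_0-w$ is jointly harmonic in $O$ and equals $H$ on $O\cap\{\varphi>\sigma\}$. By unique continuation it equals $H$ on $O\cap\{\rho>0\}$.
\end{proof}

\begin{proposition}\label{continuation}
There is $C_0\geqslant1$ such that every mixed kernel extends to a mixed kernel on $\Omega_{C_0\delta}$.
\end{proposition}

\begin{proof}
The sets $\Omega_r$ are connected, so extensions are unique and automatically invariant. Let $r$ be the infimum of the radii for which an extension exists. Then $H$ is defined on $\Omega_r$. Suppose that $r>C_0\delta$, and let $z_0=(x_0,y_0)$ satisfy $d(z_0)=r$.

Put $\kappa=\frac c2\min(r,1)$, with $c$ from Lemma~\ref{hessian}. Choose $\varphi_1$ and $\varphi_2$ vanishing at $x_0$ and $y_0$, such that at these points
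\[\dd\varphi_1=\dd_xd,\qquad\dd\varphi_2=\dd_yd,\qquad\Hess\varphi_j=\kappa\left(g-\tfrac32\,\dd\varphi_j\otimes\dd\varphi_j\right).\]
By Lemma~\ref{hessian}, $d-r-\varphi_1-\varphi_2$ has a nondegenerate minimum at $z_0$. The sum in the definition of pseudoconvexity equals $\kappa/2$ for $g_2$, and $\kappa/2+O(\delta)$ for $g_1$. It is positive if $C_0$ is large and $\delta$ is small. So Lemma~\ref{extension} extends $H$ past $z_0$.

The set $\{d=r\}$ is compact modulo $\Gamma$, so these extensions exist in balls of a common radius $3\varrho<r$. If two of the concentric balls of radius $\varrho$ meet, then each lies in the larger ball around the other. Since it also meets $\Omega_r$, the two extensions agree on it. Thus $H$ extends to $\Omega_{r-\varrho}$, contrary to the choice of $r$.
\end{proof}

\section{Rigidity via estimates near the diagonal}\label{rigidity}

Let $H$ be a mixed kernel, and suppose that $\delta>0$. We set $r=\lambda\delta$, where the constant $\lambda\geqslant2C_0$ will be fixed in Proposition~\ref{mass}. Constants appearing before that point do not depend on $\lambda$. We always take $\delta$ so small that $r$ is small. By Proposition~\ref{continuation}, $H$ is defined on $\Omega_{r/2}$.

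The kernel turns $g_2$-harmonic functions into $g_1$-harmonic ones by averaging over balls of radius $2r$. We shall bound these averages and deduce that the metrics agree, up to gauge, to a higher order than $\delta$.

\subsection{The transfer of harmonic functions}

Fix a smooth function $\chi$ with $\chi=0$ on $\left]-\infty,1\right]$ and $\chi=1$ on $\left[2,\infty\right[$. Define
\[\mu_x(y)=-\Delta_y\bigl(\chi(d(x,y)/r)\,H(x,y)\bigr),\qquad m(x)=\norm{\mu_x}_{L^1}.\]
The density $\mu_x$ is supported where $r\leqslant d\leqslant2r$, and $m$ descends to $M$. For $u$ which is $g$-harmonic in the ball of radius $3r$ around $x$, put
\[Tu(x)=\int u\,\mu_x\,\dd V.\]
By Green's formula, this integral does not change if the cutoff is altered by a function compactly supported in $\{r/2<d(x,\cdot)<3r\}$. We may therefore keep the cutoff fixed while $x$ varies slightly, and so $Tu$ is $g_1$-harmonic. In particular $T1$ is a harmonic function on $M$. It is thus a constant, which we call $m_0$.

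Since $H(x,\cdot)$ vanishes at infinity, the maximum principle gives $H(x,y)=\int G(y,\cdot)\,\mu_x\,\dd V$ for $d\geqslant2r$. Laplacian comparison gives $G\leqslant Cd^{2-n}$, and interior estimates give $\abs{\nabla^jG}\leqslant Cd^{2-n-j}$ for $j\leqslant2$ and $d\leqslant2$. Subtracting $G(y,x)$ under the integral, we obtain
\begin{equation}\label{far}
\abs H+d\abs{\nabla_yH}\leqslant C\Bigl(\abs{m_0}+\frac rd\,m(x)\Bigr)d^{2-n},\qquad4r\leqslant d\leqslant1.
\end{equation}

\begin{lemma}\label{fibre}
There are $L\geqslant4$ and $C$ such that, for small $r$ and every $x$,
\[
m(x)^2+r^{n-2}\int_{r<d<Lr}\abs{\nabla_yH}^2\,\dd V(y)\leqslant C\bigl(I(x)+m_0^2\bigr),
\]
where $I(x)=r^{n-2}\int_{r<d<Lr}\abs{\nabla_y^\perp H}^2\,\dd V(y)$.
\end{lemma}

\begin{proof}
Write $f=H(x,\cdot)$, $s=d(x,\cdot)$ and $\omega=s^{n-1}-rs^{n-2}$. As $f$ is harmonic,
\begin{multline*}
\dv\bigl(2\omega\,\p_sf\,\nabla f-\omega\abs{\nabla f}^2\p_s\bigr)\\
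=(\omega'-\omega\Delta s)(\p_sf)^2-(\omega'+\omega\Delta s)\abs{\nabla^\perp f}^2+2\omega\Hess s(\nabla f,\nabla f).
\end{multline*}
We have $\Hess s\geqslant0$ and $\Delta s=(n-1)/s+O(s)$. Hence $\omega'-\omega\Delta s=rs^{n-3}+O(s^n)$. This is at least $r^{n-2}/2$ for $r\leqslant s\leqslant Lr$, once $r$ is small in terms of $L$.

Integrate over this annulus. The inner boundary term vanishes since $\omega(r)=0$, and the outer one is bounded by \eqref{far}. With $C$ independent of $L$,
\[
\mathcal E:=r^{n-2}\int_{r<s<Lr}\abs{\nabla f}^2\leqslant C_L\,I+C\bigl(m_0^2+L^{-2}m^2\bigr).
\]
Next integrate $\p_sf$ inwards along rays from $s=Lr$. Since $\int_r^\infty s^{1-n}\,\dd s\leqslant r^{2-n}$, the Cauchy--Schwarz inequality gives
\[\int_{r<s<2r}f^2\leqslant Cr^n\sup_{s=Lr}f^2+Cr^{4-n}\mathcal E.\]
Finally $\abs{\mu_x}\leqslant C(r^{-1}\abs{\nabla f}+r^{-2}\abs f)$. Together with \eqref{far} this yields $m^2\leqslant C(\mathcal E+m_0^2+L^{-2}m^2)$, again with $C$ independent of $L$. Choose $L$ large and absorb the terms $L^{-2}m^2$.
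\end{proof}

\subsection{An identity on the product}

To bound $I$ we integrate by parts in both variables, with a multiplier tangent to the level sets of $d$. This multiplier, and the idea of pairing it with a radial identity like the one above, are those of \cite{CFKU}. Here we need an error term which is small already when $d$ is a large multiple of $\delta$.

Put $\Phi=d^2/2$ and $a=\abs{\dd_x\Phi}_g^2/\abs{\dd_x\Phi}_{g_1}^2$. Define a tensor and two vector fields on $\Omega_{r/2}$ by
\[
\mathsf A=a\,g_1^{-1}\oplus(-g^{-1}),\qquad Y=\mathsf A\,\dd\Phi,\qquad J=(YH)\,\mathsf A\,\dd H-\tfrac12\mathsf A(\dd H,\dd H)\,Y.
\]
The choice of $a$ makes $Y\Phi=0$. Consequently
\begin{equation}\label{flux}
J\Phi=(YH)^2\geqslant0.
\end{equation}

\begin{lemma}\label{rellich}
There are $R\in\left]0,1/2\right]$ and $c,C>0$ such that, for $r\leqslant d\leqslant R$,
\[\dv J\geqslant c\,d^2\abs{\nabla_y^\perp H}^2-C(\delta d+d^4)\abs{\nabla_yH}^2.\]
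\end{lemma}

\begin{proof}
The product rule gives
\begin{equation}\label{divJ}
\dv J=(YH)\dv(\mathsf A\,\dd H)-\tfrac12(\dv Y)\,\mathsf A(\dd H,\dd H)-\tfrac12(\mathcal L_Y\mathsf A)(\dd H,\dd H),
\end{equation}
where the Lie derivative is, in coordinates,
\begin{equation}\label{lie}
(\mathcal L_Y\mathsf A)(\dd H,\dd H)=(Y\mathsf A^{ij})\,\p_iH\,\p_jH-2\,\mathsf A^{ij}\,\p_iH\,(\p_jY^k)\,\p_kH.
\end{equation}
Write $\mathsf A=\mathsf A_0+\mathsf A_1$ with $\mathsf A_0=g^{-1}\oplus(-g^{-1})$, and put $Y_j=\mathsf A_j\,\dd\Phi$. Let $p=\abs{\nabla H}$ and $q=\abs{\nabla_xH+\nabla_yH}$.

The field $Y_0$ is the gradient of $\Phi$ for the indefinite metric $g\oplus(-g)$, whose connection is that of $g\oplus g$. Also $\mathsf A_0\,\dd H=(\nabla_xH,-\nabla_yH)$. So by Lemma~\ref{hessian},
\begin{equation}\label{mainterm}
-\tfrac12(\mathcal L_{Y_0}\mathsf A_0)(\dd H,\dd H)=\Hess\Phi(\mathsf A_0\,\dd H,\mathsf A_0\,\dd H)\geqslant c\bigl(q^2+d^2\abs{\nabla_y^\perp H}^2\bigr).
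\end{equation}

For the other terms, place $x$ and $y$ in one chart from a fixed finite atlas of $M$, and let $D_j=\p_{x_j}+\p_{y_j}$. These fields are tangent to the diagonal, where $\dd\Phi$ vanishes, so $D_j\,\dd\Phi=O(d)$. Since $\abs{\dd_x\Phi}_g=d$, the definition of $a$ gives
\[
\abs{\mathsf A_1}+\abs{D\mathsf A_1}+d\abs{\p\mathsf A_1}\leqslant C\delta,\qquad\abs{Y_1}+\abs{DY_1}+d\abs{\p Y_1}\leqslant C\delta d.
\]
Furthermore $Y_0=\sum_j(x_j-y_j)D_j+O(d^2)$, where the remainder has first derivatives $O(d)$. We also have
\[D_jH=O(q+d\,p),\qquad\mathsf A_0\,\dd H=\sum_j(\nabla_xH)^jD_j+O(q+d\,p).\]

Now use \eqref{lie} for the three remaining parts of $\mathcal L_Y\mathsf A$.
\begin{itemize}
\item In $\mathcal L_{Y_0}\mathsf A_1$ we have $Y_0\mathsf A_1^{ij}=O(\delta d)$ and $(\p_jY_0^k)\,\p_kH=O(q+d\,p)$.
\item In $\mathcal L_{Y_1}\mathsf A_0$ we have $Y_1\mathsf A_0^{ij}=O(\delta d)$, and the derivative of $Y_1^k$ along $\mathsf A_0\,\dd H$ is $O(\delta q+\delta d\,p)$.
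\item The tensor $\mathcal L_{Y_1}\mathsf A_1$ is $O(\delta^2)$.
\end{itemize}
As $\delta\leqslant d$, they contribute $O(\delta pq+\delta d\,p^2)$ in total.

In the first term of \eqref{divJ}, the two equations for $H$ give $\dv(\mathsf A\,\dd H)=O(\delta p/d)$, while $YH=O(d\,q+\delta d\,p)$. In the second term, $\dv Y=\Delta_x\Phi-\Delta_y\Phi+O(\delta)=O(d^2+\delta)$ and $\mathsf A(\dd H,\dd H)=O(pq+\delta p^2)$. Altogether,
\[\dv J\geqslant c\bigl(q^2+d^2\abs{\nabla_y^\perp H}^2\bigr)-C(\delta+d^2)\,pq-C\delta d\,p^2.\]
The subtracted terms are at most $\frac c2q^2+C(\delta d+d^4)p^2$. Since $p^2\leqslant2q^2+3\abs{\nabla_yH}^2$, the claim follows for small $R$.
\end{proof}

\begin{proposition}\label{mass}
If $\lambda$ is a sufficiently large constant and $\delta$ is sufficiently small, then $m_0\neq0$ and $\norm m_{L^2(M)}\leqslant C\abs{m_0}r^{-1/2}$.
\end{proposition}

\begin{proof}
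Integrate Lemma~\ref{rellich} over the compact manifold $\{r\leqslant d\leqslant R\}/\Gamma$. By \eqref{flux}, the outward flux through the inner boundary is nonpositive, and we discard it. The flux through $\{d=R\}$ is at most $C\int_M(m_0^2+r^2m^2)$, by \eqref{far} and interior estimates for the Laplacian of $g_1\oplus g_2$. Hence
\[
r^{4-n}\int_MI\leqslant C\int_M\Bigl(m_0^2+r^2m^2+\int_{r<d<R}(\delta d+d^4)\abs{\nabla_yH}^2\,\dd V(y)\Bigr).
\]
By Lemma~\ref{fibre}, the part $d<Lr$ of the inner integral is at most $C(\delta/r+r^2)\,r^{4-n}(I+m_0^2)$. By \eqref{far}, and because $n\geqslant3$, the rest is at most
\[
C\int_r^R(\delta s+s^4)\Bigl(m_0^2+\frac{r^2}{s^2}\,m^2\Bigr)s^{1-n}\,\dd s\leqslant Cr^{3-n}m_0^2+C(\delta r^{3-n}+r^{5-n})\,m^2.
\]
Divide by $r^{4-n}$ and use Lemma~\ref{fibre} once more. This gives
\[\int_MI\leqslant\frac{Cm_0^2}r+C\Bigl(\frac1\lambda+r\Bigr)\int_MI.\]
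Fix $\lambda$ large, and then take $\delta$ small, so that the last term is absorbed. Lemma~\ref{fibre} now gives the bound for $m$. If $m_0=0$, then every $\mu_x$ vanishes. Then $H=0$ on $\Omega_{2r}$, and $H\equiv0$ by unique continuation, which is excluded.
\end{proof}

\subsection{From the kernel to the metrics}

Define a symmetric tensor $k$ on $M$, and an operator $\mathcal D$ on vector fields, by
\[
\frac{\dd V_{g_1}}{\dd V_g}\,g_1^{-1}=g^{-1}+k,\qquad(\mathcal DW)^{ij}=\nabla^iW^j+\nabla^jW^i-(\dv W)\,g^{ij}.
\]
A function $f$ is $g_1$-harmonic exactly when $\dv((g^{-1}+k)\,\dd f)=0$. For $n\geqslant3$ the matrix map $g_1\mapsto\sqrt{\det g_1}\,g_1^{-1}$ has a smooth inverse, so $\norm k_{C^2}$ is comparable to $\delta$.

The Lie derivative of $g^{-1}\dd V$ along $W$ is $-\mathcal DW\,\dd V$. Taking the Lie derivative of the Laplace equation therefore gives
\begin{equation}\label{commutator}
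\Delta(Wu)=\dv\bigl((\mathcal DW)\,\dd u\bigr)\qquad\text{whenever }\Delta u=0.
\end{equation}

\begin{proposition}\label{almostgauge}
There are a smooth vector field $W$ on $M$ and a constant $b_0$ such that
\[\norm{k+\mathcal DW-b_0\,g^{-1}}_{H^{-2}(M)}\leqslant C\delta^{3/2}.\]
\end{proposition}

\begin{proof}
Normalize $H$ so that $m_0=1$, and put $W(x)=\int\exp_x^{-1}(y)\,\mu_x(y)\,\dd V(y)$. This field descends to $M$, and $\abs W\leqslant2rm$. Let $u$ be $g$-harmonic in a ball of fixed size, with $\norm u_{C^2}\leqslant C$. Taylor's formula gives, in the concentric ball of half the radius,
\[Tu=u+Wu+e,\qquad\abs e\leqslant Cr^2m.\]
By Proposition~\ref{mass}, $\norm W_{L^2}\leqslant C\delta^{1/2}$ and $\norm e_{L^2}\leqslant C\delta^{3/2}$.

Let $B=k+\mathcal DW$. Since $Tu$ is $g_1$-harmonic, \eqref{commutator} gives
\[\dv(B\,\dd u)=-\Delta e-\dv\bigl(k\,\dd(Wu+e)\bigr).\]
The right-hand side is $O(\delta^{3/2})$ in $H^{-2}$. Write $B=B^\circ+b\,g^{-1}$ with $B^\circ$ trace-free. Then the left-hand side equals $\langle B^\circ,\Hess u\rangle+\langle\dv B,\dd u\rangle$.

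Near any point there are finitely many harmonic functions whose pairs $(\dd u,\Hess u)$ form a frame for the bundle of covectors and trace-free symmetric tensors. Indeed, solve the Dirichlet problem in a small normal coordinate ball, with boundary values running through a basis of the homogeneous harmonic polynomials of degrees one and two. After rescaling, Schauder estimates show that the solutions are $C^4$-close to these polynomials. The radius can be chosen uniformly, and the dual frame is then uniformly bounded in $C^2$.

Multiplication by $C^2$ functions is bounded on $H^{-2}$. With a partition of unity we conclude that
\[\norm{B^\circ}_{H^{-2}(M)}+\norm{\dv B}_{H^{-2}(M)}\leqslant C\delta^{3/2}.\]
It follows that $\nabla b=\dv B-\dv B^\circ$ is $O(\delta^{3/2})$ in $H^{-3}$. As $M$ is closed and connected, $b$ differs from its mean value $b_0$ by $O(\delta^{3/2})$ in $H^{-2}$.
\end{proof}

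\subsection{Finishing the proofs}

It remains to fix the gauge and interpolate, as in the local rigidity arguments of \cite{CDS, GL}.

\begin{lemma}\label{gauge}
If $g_1$ and $g_2$ are sufficiently $C^N$-close to $g_0$, there are $c>0$ and a smooth diffeomorphism $F$ isotopic to the identity, such that the tensor $k$ of the pair $(cF^\ast g_1,g_2)$ is $L^2$-orthogonal to $g^{-1}$ and to the range of $\mathcal D$. Moreover $cF^\ast g_1\to g_0$ in $C^{N-4}$ as $g_1,g_2\to g_0$ in $C^N$.
\end{lemma}

\begin{proof}
For a small vector field $V\in C^{N-3,1/2}$ and a small $s\in\R$, put $F(x)=\exp^{g_0}_x(-V(x))$ and $c=e^{2s/(n-2)}$. Let $k(V,s)$ be the tensor of the pair $(cF^\ast g_1,g_2)$. We must solve
\[\Bigl(\mathcal D^\ast k(V,s),\ \int_M\tr k(V,s)\,\dd V_g\Bigr)=0\qquad\text{in }C^{N-5,1/2}\times\R.\]
The left-hand side is a $C^1$ function of $(V,s)$ and of $g_1,g_2\in C^N$. At $g_1=g_2=g_0$ and $(V,s)=0$, its derivative in $(V,s)$ is $\mathcal T^\ast\mathcal T$, where $\mathcal T(V,s)=\mathcal DV+s\,g^{-1}$.

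The symbol $V\mapsto\zeta\otimes V+V\otimes\zeta-(\zeta\cdot V)\,g^{-1}$ of $\mathcal D$ is injective for $\zeta\neq0$, as one sees by first taking its trace $(2-n)\,\zeta\cdot V$. So $\mathcal T^\ast\mathcal T$ is Fredholm of index zero. If $\mathcal T(V,s)=0$, then $(2-n)\dv V=ns$. Integration gives $s=0$, and then $V$ is a Killing field. By Bochner's theorem $V=0$.

Thus $\mathcal T^\ast\mathcal T$ is invertible, and the implicit function theorem provides a small solution $(V,s)$. The field $V$ is smooth, since it solves an elliptic system with smooth coefficients.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kernelRigidity}]
Take $c$ and $F$ from Lemma~\ref{gauge}. The isotopy lifts $F$ to a map $\widetilde F$ which commutes with $\Gamma$ and moves points a bounded distance. If $H$ is a mixed kernel for $(g_1,g_2)$, then $H(\widetilde Fx,y)$ is one for $(cF^\ast g_1,g_2)$. We may therefore replace $g_1$ by $cF^\ast g_1$, and must show that $\delta=0$.

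Suppose that $\delta>0$. Orthogonality and Proposition~\ref{almostgauge} give
\[
\norm k_{L^2}^2=\langle k,\,k+\mathcal DW-b_0\,g^{-1}\rangle\leqslant C\delta^{3/2}\norm k_{H^2}\leqslant C\delta^{5/2}.
\]
The tensor $k$ is uniformly bounded in $C^{N-4}$, and $N-4=10(n+2)$. By Sobolev embedding and interpolation,
\[
\delta\leqslant C\norm k_{H^{n+2}}\leqslant C\norm k_{L^2}^{9/10}\norm k_{H^{10(n+2)}}^{1/10}\leqslant C\delta^{9/8}.
\]
This is impossible when the neighbourhood of $g_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{existence} provides a mixed kernel, and Theorem~\ref{kernelRigidity} gives the conclusion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{green}]
The hypothesis implies $K_1\leqslant CK_2$ on $X\times\p X$. So the positive $g_1$-harmonic function $u=\int K_1(\cdot,\xi)\,\dd\nu_2(\xi)$ is at most $C$. Applying the uniqueness in (M1) to the decomposition $C=u+(C-u)$ gives $\nu_2\leqslant C\nu_1$. Hence Theorem~\ref{main} applies.
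\end{proof}

\end{document}
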